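\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}

\def\bR{\mathbb R}\def\bZ{\mathbb Z}\def\bC{\mathbb C}
\def\cF{\mathcal F}\def\cH{\mathcal H}\def\cL{\mathcal L}\def\cM{\mathcal M}
\def\la{\lambda}\def\La{\Lambda}\def\ph{\varphi}\def\de{\partial}
\def\lan{\langle}\def\ran{\rangle}\def\ls{\lesssim}
\def\SL{\widetilde{\rm SL}_2}\def\Nil{{\rm Nil}}\def\Sol{{\rm Sol}}\def\Op{{\rm Op}}

\title{Marked length spectrum rigidity of geometric three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a closed three-manifold with one of Thurston's eight geometries, we ask whether its marked length spectrum determines it among all nearby Riemannian metrics. We show that the answer is positive exactly for $H^3$, $E^3$, $H^2\times\bR$, $\Nil$ and $\SL$. No assumption on volume, curvature or symmetry is made on the nearby metric. The last two geometries have conjugate points, and include the Sasaki metric on the unit tangent bundle of a hyperbolic surface.

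In the second part we construct deformations with constant marked length spectrum in the other three geometries. In particular, rigidity fails on every closed $\Sol$ manifold.
\end{abstract}

\maketitle

\section*{Introduction}

Let $(M,g)$ be a closed Riemannian manifold and $L_g$ its {\it marked length spectrum}, i.e., the function assigning to each free homotopy class of loops the least length of its members. Burns and Katok \cite{BK} conjectured that $L_g$ determines $g$ among negatively curved metrics. This was proved for surfaces in \cite{C,O}. In any dimension, Guillarmou and Lefeuvre \cite{GL} proved that a nonpositively curved metric with Anosov geodesic flow is determined by $L_g$ among all nearby metrics.

Much less is known when the geodesic flow is not Anosov. For flat tori of dimension at least three, local rigidity was recently obtained by Marques, Neves and Sun \cite{MNS}, in the stronger form involving only the stable norm. Eberlein \cite{E} studied the marked length spectrum of two-step nilmanifolds, comparing them with one another. Croke and Kleiner \cite{CK} treated manifolds with a parallel vector field, assuming a conjugacy of the geodesic flows. There are also rigidity theorems for Anosov magnetic systems \cite{A,BMR}. In terms of circle bundles, these concern metrics which are already invariant under the circle action.

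In this paper we solve the local problem for the model geometries of dimension three. Our conclusion is the following: {\it a closed geometric three-manifold is determined by its marked length spectrum among all nearby metrics if and only if it is aspherical and its geometry is not $\Sol$}. The cases $H^3$ and $E^3$ are due to \cite{GL} and \cite{MNS}. The main new case is $\SL$. There the metric has conjugate points, and the geodesic flow is integrable on one open part of the phase space and chaotic on another \cite{BVY}. Our statement is local, in a $C^N$ topology with $N$ large, and we make no claim about distant metrics.

The nonlinear scheme, recalled in Section \ref{s:rigid}, is that of \cite{CDS,GL}: one fixes a gauge, uses the positivity of the integrals of the perturbation along shortest loops, and concludes by interpolation. The linear estimate needed by this scheme must be found by other means, because the shortest loops are far from being dense in the unit tangent bundle.

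In Section \ref{s:bundles} we decompose tensors on a circle bundle according to the joint spectrum of two invariant differential operators. On each component the geodesic vector field becomes a Jacobi matrix, as in \cite{GK}, depending linearly on the slope of the geodesic. In Section \ref{s:approx} we prove that a tensor is nearly trivial as soon as the transport equation can be nearly solved to fifth order in the slope. Such solutions are constructed in Sections \ref{s:hyp} and \ref{s:nil}, over hyperbolic surfaces and over tori respectively.

Finally, in Section \ref{s:flex} we treat $S^3$, $S^2\times\bR$ and $\Sol$.

\section{Locally rigid metrics}\label{s:rigid}

A metric on a closed connected three-manifold is called {\it geometric} if its lift to the universal cover is invariant under the full group of one of Thurston's geometries. We refer to \cite{S} for their description. All values of the scale parameters are allowed.

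\begin{definition}
A metric $g_0$ is {\rm locally rigid} if there are $N$ and $\varepsilon>0$ such that every smooth metric $g$ with $\|g-g_0\|_{C^N}<\varepsilon$ and $L_g=L_{g_0}$ is isometric to $g_0$.
\end{definition}

\begin{theorem}\label{main}
A geometric metric on a closed three-manifold is locally rigid if the geometry is $H^3$, $E^3$, $H^2\times\bR$, $\Nil$ or $\SL$. It is not locally rigid if the geometry is $S^3$, $S^2\times\bR$ or $\Sol$.
\end{theorem}

By \cite[Thm.~1]{GL}, a nonpositively curved metric with Anosov geodesic flow is locally rigid. This covers $H^3$. In the other four rigid cases, $M$ is finitely covered, up to scaling, by a flat torus or by one of the circle bundles of Section \ref{s:bundles}, cf. \cite[\S4]{S}.

By $\nabla w$ we denote the {\it symmetrized} covariant derivative of a one-form $w$. A symmetric 2-tensor is {\it solenoidal} if it is $L^2$-orthogonal to all $\nabla w$.

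\begin{proposition}\label{key}
Let $(M,g_0)$ be a flat three-torus or a circle bundle as in Section \ref{s:bundles}. There are $N_0$ and $C,\delta>0$ with the following property. If $f$ is solenoidal, $\rho=\|f\|_{C^{N_0}}$ is small enough and $L_{g_0+f}=L_{g_0}$, then
$$\|f\|_{L^2}\le C\rho^{1+\delta}.$$
\end{proposition}

\begin{proof}[Proof of the first part of Theorem \ref{main}]
If $g$ is close to $g_0$ in $C^{N+3}$, there is a diffeomorphism $\phi$, isotopic to the identity, such that $f=\phi^*g-g_0$ is solenoidal and small in $C^N$. This is the slice theorem \cite{Eb}. It follows from the implicit function theorem applied to $\xi\mapsto{\rm div}_{g_0}((\exp\xi)^*g)$, between H\"older spaces of vector fields orthogonal to the Killing fields.

The hypotheses on $f$ pass to finite covers, so Proposition \ref{key} applies. With $\eta=(N_0+2)/N$, interpolation gives
$$\rho\le C\|f\|_{L^2}^{1-\eta}\|f\|_{C^N}^\eta\le C\rho^{(1+\delta)(1-\eta)}\|f\|_{C^N}^\eta .$$
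Choose $N$ with $(1+\delta)(1-\eta)\ge1$. If $\|f\|_{C^N}$ is small, then $\rho=0$.
\end{proof}

Until the end of Section \ref{s:nil}, $f$ is as in Proposition \ref{key} and $N_0$ is a large absolute constant. The positive constants $c,C,\delta$, and those implicit in $\ls$, depend only on $g_0$ and may change from line to line. A quantity is {\it negligible} if it is $O(\rho^{1+\delta})$. Two remarks will be used often.
\begin{enumerate}
\item[(a)] A quantity which is $O(\rho t^c+\rho^{1+\delta}t^{-C})$ is negligible, if we are free to take $t\asymp\rho^\eta$ with $\eta>0$ small.
\item[(b)] If a function on an interval is negligible and its derivative of order $k+1$ is $O(\rho)$, its derivatives of order at most $k$ are negligible. This is the Landau--Kolmogorov inequality. The constants are polynomial in the inverse length of the interval.
\end{enumerate}

Consider the loops in a given class, parametrized on $[0,T]$, with $T\ge c$. Let $E_0$ be their least $g_0$-energy and $\cM$ the set of minimizers. In our applications $E_0\ls T$. We call the class {\it stable} if every loop of energy $E_0+d^2$, with $d\le cT^{-C}$, is within $O(T^Cd)$ of some element of $\cM$, uniformly for the position and in $L^2$ for the velocity. We write $\int_\gamma f=\int_0^Tf(\dot\gamma,\dot\gamma)\,dt$.

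\begin{lemma}\label{var}
For every $\gamma\in\cM$, $\int_\gamma f\ge0$. If the class is stable, then $\min_{\cM}\int_\gamma f\ls T^C\rho^2$.
\end{lemma}

\begin{proof}
The least energy is the square of the least length divided by $T$. Hence it equals $E_0$ also for $g_0+f$, and this gives the first statement.

Let $\beta$ be a minimizer for $g_0+f$, with $g_0$-energy $E_0+d^2$. Then $d^2=-\int_\beta f\ls T\rho$. We may assume that $\rho$ is less than a large negative power of $T$, times a small constant, since otherwise the statement is trivial. Stability then gives $\gamma\in\cM$ with
$$\int_\gamma f\le-d^2+CT^C\rho d\ls T^{2C}\rho^2.\qedhere$$
\end{proof}

For completeness we include the flat case, which is known from \cite{MNS}.

\begin{proof}[Proof of Proposition \ref{key} for $M=\bR^3/\bZ^3$]
Let $p\in\bZ^3\setminus\{0\}$, $T=|p|$ and $v=p/|p|$. The excess energy of a loop $\beta$ in the class $p$ is $\int|\dot\beta-v|^2$, so the class is stable. By Lemma \ref{var},
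$$\sum_{\xi\cdot p=0}\widehat f(\xi)(v,v)\,e^{2\pi i\xi\cdot x}$$
is nonnegative and its minimum is $O(|p|^C\rho^2)$.

Given a unit vector $v_0$ and a large integer $q$, take $p\equiv(1,q,q^2)$ mod $q^3$ within $O(q^3)$ of $q^4v_0$. Every $\xi\ne0$ with $\xi\cdot p=0$ has a coordinate of modulus at least $q/2$. Therefore $|\widehat f(0)(v_0,v_0)|\ls\rho/q+q^C\rho^2$, and $\widehat f(0)$ is negligible.

By positivity, $|\widehat f(\xi)(v,v)|\le\widehat f(0)(v,v)$ whenever $\xi\cdot v=0$. Since $f$ is solenoidal, $\widehat f(\xi)$ is determined by its restriction to this plane. So all Fourier coefficients are uniformly negligible. They are also $O(\rho|\xi|^{-N_0})$, and (a) concludes the proof.
\end{proof}

\section{Invariant differential operators on circle bundles}\label{s:bundles}

Let $\Sigma$ be a closed oriented surface of constant curvature $\kappa\in\{0,-1\}$ and $M\to\Sigma$ a principal $\bR/\ell\bZ$-bundle with generator $Z$. Let $\theta$ be a connection form with $\theta(Z)=1$ and $d\theta=b\cdot{\rm area}$, where $b\ge0$ is constant. We set $g_0=g_\Sigma+\theta^2$. For $\kappa=-1$ the geometry is $H^2\times\bR$ if $b=0$ and $\SL$ if $b>0$. For $\kappa=0$ we assume $b>0$, and the geometry is $\Nil$.

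Let $\cF$ be the bundle of horizontal unit vectors $v$ on $M$, with its invariant probability measure. Besides $Z$, it carries the generator $V$ of the rotations of $v$ and two vector fields $X,Y$. These move the base point horizontally in the directions $v$ and $v^\perp$, transporting $v$ by parallelism on $\Sigma$. The field $Z$ commutes with the others, and
$$[V,X]=Y,\qquad[V,Y]=-X,\qquad[X,Y]=\kappa V-bZ .$$

A geodesic with velocity $v+sZ$ has constant slope $s$, and its projection to $\Sigma$ has geodesic curvature $-bs$. These geodesics are therefore the projections of the orbits of
$$D_s=X+sW,\qquad W=Z-bV .$$

A function $u$ has {\it mode} $m$ if $Vu=imu$. We identify a symmetric 2-tensor $f$ with the family of functions
$$f(s)=f(v+sZ,v+sZ)=f_0+sf_1+s^2f_2 .$$
Here $f_0$ has modes $0,\pm2$, $f_1$ has modes $\pm1$ and $f_2$ has mode $0$. In the same way a one-form is $w(s)=w_0+sw_1$, with modes $\pm1$ and $0$, and
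\begin{equation}\label{pot}
(\nabla w)(s)=D_sw(s)=Xw_0+s(Xw_1+Ww_0)+s^2Ww_1 .
\end{equation}

The operators $Z$ and $\Omega=X^2+Y^2+\kappa V^2-2bZV$ commute with $X,Y,V,Z$. Once the eigenvalues of $Z$ and $V$ are fixed, $\Omega$ is an elliptic operator on a line bundle over $\Sigma$. So $L^2(\cF)$ is the sum of the joint eigenspaces $Z=i\la$, $\Omega=-\mu$, where $\la\in(2\pi/\ell)\bZ$.

Following \cite{GK}, put $X_\pm=\frac12(X\mp iY)$. These operators shift the mode by $\pm1$, and $X_+^*=-X_-$. On the functions of mode $m$ in a joint eigenspace, $X_+^*X_+=a_m^2$ and $X_-^*X_-=a_{m-1}^2$, where
\begin{equation}\label{am}
4a_m^2=\mu-\kappa m(m+1)+b\la(2m+1),\qquad a_m^2-a_{m-1}^2=\tfrac12(b\la-\kappa m).
\end{equation}

It follows that $L^2(\cF)$ is an orthogonal sum of subspaces $\cH$, invariant under the flows of our vector fields, which we call {\it chains}. A chain has an orthonormal basis $\{e_m\}_{m\in I}$, with $I$ an interval of integers and $e_m$ of mode $m$, such that
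\begin{equation}\label{jacobi}
Xe_m=i(a_me_{m+1}+a_{m-1}e_{m-1}),\qquad We_m=i(\la-bm)e_m .
\end{equation}
Here $a_m>0$ if $m,m+1\in I$, and $a_m=0$ if exactly one of them is in $I$.

Only the chains for which $I$ meets $[-2,2]$ are relevant. We call $\La=2+|\la|+|\mu|^{1/2}$ the {\it size} of such a chain, and denote by $f_\cH$ the tensor obtained by projecting $f_0,f_1,f_2$ to $\cH$. The $e_m$ are eigenfunctions of the elliptic operator $X^2+Y^2+V^2+Z^2$. Hence there are $O(\La^4)$ chains of size at most $\La$, and
\begin{equation}\label{size}
\|f_\cH\|\ls\La^{-N_0}\rho,\qquad\|e_m\|_{C^k}\ls(\La+|m|)^{k+3},\qquad a_m\ls\La+|m| .
\end{equation}

When a chain is fixed, {\it negligible} will mean $O(\La^C\rho^{1+\delta})$. Separating the chains with $\La\le\rho^{-\eta}$ from the others, we see that Proposition \ref{key} follows if every $f_\cH$ is negligible. By complex conjugation we may assume that $\la\ge0$.

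The $L^2$ norm of a tensor is a weighted $\ell^2$ sum of the norms of its six components. So $f_\cH$ is orthogonal to $\nabla w$ whenever $w_0,w_1\in\cH$, and
\begin{equation}\label{orth}
\|f_\cH\|\le\|f_\cH-\nabla w\| .
\end{equation}

\section{Approximate solutions of the transport equation}\label{s:approx}

Fix a chain $\cH$ with $\la\ge0$. In this section $f_j$ denotes the projection of $f_j$ to $\cH$, and $f_j=0$ for $j\ge3$. We write $u^m=\lan u,e_m\ran$, with $u^m=0$ for $m\notin I$. Put $m_*=\lceil b\la\rceil+5$ if $\kappa=-1$, and $m_*=C\La^2$ if $\kappa=0$.

\begin{definition}
An {\rm approximate solution} on $\cH$ consists of $u_0,\dots,u_5\in\cH$, of norm $O(\La^C\rho)$ and with modes in $[-m_*,2]$, such that, with $u_{-1}=0$,
\begin{equation}\label{formal}
Xu_j+Wu_{j-1}-f_j\quad\text{is negligible for }0\le j\le5 .
\end{equation}
\end{definition}

\begin{proposition}\label{alg}
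If there is an approximate solution on $\cH$, then $f_\cH$ is negligible.
\end{proposition}

\begin{proof}
Let $w_0$ be the part of $u_0$ with modes $\pm1$, and $w_1$ the part of $u_1$ with mode $0$. It suffices to prove that
\begin{equation}\label{goal}
u_0^m\text{ is negligible for }|m|\ge2,\qquad u_1^m,u_2^m\text{ are negligible for }|m|\ge1 .
\end{equation}
In fact, take in \eqref{formal} the even modes for $j=0$, the odd modes for $j=1$ and the mode $0$ for $j=2$. By \eqref{pot}, $f_\cH-\nabla w$ is negligible, and \eqref{orth} applies. If $I$ is a single point, then $X=0$ on $\cH$ and this argument works without \eqref{goal}. We exclude this case.

{\it Case 1: $b>0$ and $I$ is unbounded above.} We have $a_m\ge c$ for $m\in I\cap[-2,2]$. For large $\la$ this follows from \eqref{am}. For each of the finitely many other pairs $(\la,m)$, $a_m^2$ is a nonzero eigenvalue of a fixed elliptic operator.

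The mode $m+1$ of \eqref{formal} expresses $a_mu_j^m$ in terms of $u_j^{m+2}$, $u_{j-1}^{m+1}$ and $f_j^{m+1}$. The last term vanishes for $m\ge2-j$. By induction on $j$ and descending induction on $m$,
\begin{equation}\label{top}
u_j^m\text{ is negligible for }m\ge\max(2-j,-2).
\end{equation}

Write $\approx$ for equality up to $O(\La^C\rho^{2+\delta})$. By \eqref{top},
$$\lan u_3,f_2\ran\approx\lan u_4,f_1\ran\approx\lan u_5,f_0\ran\approx0 .$$
Since $X$ and $W$ are skew-symmetric, \eqref{formal} gives
\begin{align*}
\lan Wu_2,u_2\ran&\approx\lan u_3,Xu_2\ran\approx\lan u_3,f_2-Wu_1\ran\approx\lan Wu_3,u_1\ran\\
&\approx\lan u_4,Xu_1\ran\approx\lan u_4,f_1-Wu_0\ran\approx\lan Wu_4,u_0\ran\\
&\approx\lan u_5,Xu_0\ran\approx\lan u_5,f_0\ran\approx0 .
\end{align*}
The left-hand side equals $i\sum(\la-bm)|u_2^m|^2$. The modes $m\ge0$ of $u_2$ are negligible by \eqref{top}, and $\la-bm\ge b$ on the others. Hence $u_2$ is negligible.

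Now \eqref{formal} with $j=2$ shows that $u_1^m$ is negligible for $m\le-1$. Then \eqref{formal} with $j=1$ shows that $u_0^m$ is negligible for $m\le-2$. Together with \eqref{top}, this gives \eqref{goal}.

{\it Case 2: $b=0$.} By \eqref{am}, $a_m^2\ge\frac12$ for $m\in I$, $m\ge1$, and $a_{m-1}^2\ge\frac12$ for $m\in I$, $m\le-1$. The induction used for \eqref{top} can be run from both ends of $[-5,2]$. It shows that $u_j^m$ is negligible for $|m|\ge\max(2-j,1)$.

{\it Case 3: $b>0$ and $I$ has a largest element $m_1$.} By \eqref{am}, $b\la-\kappa m_1=-2a_{m_1-1}^2<0$. So $\kappa=-1$, $m_1\in\{-1,-2\}$ and $b\la<2$. There are finitely many such pairs $(\la,m_1)$, hence $a_{m-1}^2\ge-\frac12(b\la+m)\ge c$ for all $m\in I$. Since $m_*\le7$, the induction from below gives \eqref{goal} as in Case 2.
\end{proof}

\section{The case where $\Sigma$ is hyperbolic}\label{s:hyp}

We call $y\in\cF$ {\it periodic}, with period $T$, if $e^{TX}y=e^{\zeta Z}y$ for some $\zeta$. The period need not be minimal. For $|\sigma|\le1$ define $h$, $r_\sigma$ and $s$ by
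$$h=\frac\sigma{1+b^2},\qquad\sinh r_\sigma=bh,\qquad s=\frac h{\cosh r_\sigma},$$
and let $\Phi_\sigma=e^{r_\sigma Y}$. The commutation relations give
\begin{equation}\label{conj}
(X+\sigma Z)(u\circ\Phi_\sigma)=\cosh r_\sigma\,(D_su)\circ\Phi_\sigma .
\end{equation}

\begin{lemma}\label{hypmin}
Let $y$ be periodic and $\zeta+\sigma T\in\ell\bZ$. The projection to $M$ of the loop $t\mapsto\Phi_\sigma e^{t(X+\sigma Z)}y$, $0\le t\le T$, is a minimizer. All minimizers in its class are obtained from it by translations along $Z$ and in $t$, and the class is stable.
\end{lemma}

\begin{proof}
In Fermi coordinates along the geodesic defined by $y$, the metric of the universal cover is
$$dr^2+\cosh^2r\,dx^2+(dz-b\sinh r\,dx)^2 .$$
The loops in the class lift to paths whose endpoints differ by $(T,0,\sigma T)$ in the coordinates $(x,r,z)$. With $\nu=\dot z-b\sinh r\,\dot x$, the squared speed equals
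\begin{multline*}
2\dot x+2h\dot z-1-(1+b^2)h^2\\
+\dot r^2+(\nu-h)^2+\Big(\cosh r\,\dot x-\frac{1+bh\sinh r}{\cosh r}\Big)^2+\Big(\frac{\sinh r-bh}{\cosh r}\Big)^2 .
\end{multline*}
The integral of the first line depends only on the class. The four squares vanish exactly when $r=r_\sigma$, $\dot x=1$ and $\dot z=\sigma$.

If their integral $d^2$ is small, the first and the last give $r-r_\sigma=O(d)$ in $H^1$, hence uniformly. The other two give $\dot x-1=O(d)$ and $\dot z-\sigma=O(d)$ in $L^2$. This proves stability.
\end{proof}

Put $F_\sigma=\cosh^2r_\sigma\,f(s)\circ\Phi_\sigma$, and let $F_{\sigma,\la}$ be its component with $Z=i\la$. The derivatives of these functions, in $\sigma$ and on $\cF$, are $O(\rho)$ up to order $N_0$. For periodic $y$, set
$$m(y,\sigma)=\frac1T\int_0^TF_{\sigma,0}(e^{tX}y)\,dt .$$

\begin{lemma}\label{means}
We have $|m(y,\sigma)|\ls T^C\rho^{1+\delta}$. If $\la>0$ and $\la(\zeta+\sigma T)\in2\pi\bZ$, then
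$$\Big|\frac1T\int_0^Te^{i\la\sigma t}F_{\sigma,\la}(e^{tX}y)\,dt\Big|\le m(y,\sigma).$$
\end{lemma}

\begin{proof}
Assume that $(\zeta+\sigma T)/\ell=p/q$ in lowest terms. By Lemmas \ref{var} and \ref{hypmin}, applied with period $qT$, the function
$$G(z)=\frac1{qT}\int_0^{qT}F_\sigma\big(e^{t(X+\sigma Z)}e^{zZ}y\big)\,dt$$
is nonnegative and its minimum is $O((qT)^C\rho^2)$. Its mean is $m(y,\sigma)$. The integral in the second statement is one of its Fourier coefficients, and this proves that statement.

Moreover, $G(z)$ is an average of Riemann sums with $q$ equally spaced nodes on the fibres. So $G-m(y,\sigma)=O(\rho/q)$, and
$$|m(y,\sigma)|\ls\rho/q+(qT)^C\rho^2 .$$
If $q$ is a large prime, every $\sigma$ is within $O(1/q)$ of a value for which this holds. Now use (a).
\end{proof}

We recall the closing property of the geodesic flow of $\Sigma$, cf. \cite[Ch.~18]{KH}. Given an orbit segment of length $L\ge1$, there is a closed orbit, of period between $L$ and $L+C$, whose distance from it at time $t\in[0,L]$ is $O(e^{-c\min(t,L-t)})$.

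The next lemma is an approximate Liv\v sic theorem with a parameter. For $\la=0$ and fixed $\sigma$, it is a weak form of a result in \cite{GoL}.

\begin{lemma}\label{livsic}
Let $\la\ge0$. For $|\sigma|\le\frac12$ there are $U_\sigma,R_\sigma\in L^2(\cF)$ such that
$$(X+\sigma Z)U_\sigma=F_{\sigma,\la}-R_\sigma,\qquad\|R_\sigma\|\ls(1+\la)\rho^{1+\delta},$$
and $\|\de_\sigma^kU_\sigma\|\ls\rho$ for $k\le6$.
\end{lemma}

\begin{proof}
Take $L=\rho^{-\eta}$ with $\eta$ small.

Assume first that $\la=0$. By Lemma \ref{means} and (b), $\de_\sigma^km(y,\sigma)=O(T^C\rho^{1+\delta})$ for $k\le6$. By the closing property, the functions $S_t=\int_0^tF_{\sigma,0}\circ e^{t'X}dt'$ and their first six $\sigma$-derivatives are $O(\rho)$ for $t\le L$. We take
$$U_\sigma=-\frac1L\int_0^LS_t\,dt,\qquad R_\sigma=\frac{S_L}L .$$

Let now $\la>0$. For a family $G_\tau$ of functions with $Z=i\la$, of class $C^2$ and supported in $|\tau|<1$, define
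$$\Op(G)(y)=\frac\la{2\pi}\int_\bR\Big(\int_\bR e^{i\la\tau t}G_\tau(e^{tX}y)\,d\tau\Big)dt .$$
The inner integral is $O((1+\la|t|)^{-2})$, so $\Op(G)$ is bounded by the $C^2$ norm of $G$ in $\tau$. Write $X=-i\la S$, with $S$ self-adjoint. Then
$$(X+\sigma Z)\Op(G)=\Op\big(i\la(\sigma-\tau)G_\tau\big),$$
and $\Op(\chi(\tau)G)=\chi(S)G$ if $G$ does not depend on $\tau$.

Fix $\chi\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac34,\frac34]$, and set $R=\Op(\chi(\tau)F_{\tau,\la})$,
$$U_\sigma=\Op\Big(\chi(\tau)\frac{F_{\tau,\la}-F_{\sigma,\la}}{i\la(\tau-\sigma)}\Big)+\frac{1-\chi(S)}{i\la(\sigma-S)}F_{\sigma,\la}.$$
The equation holds with $R_\sigma=R$, and so do the bounds on $U_\sigma$.

It remains to estimate $R$. If $y$ is periodic, Poisson summation gives
$$R(y)=\sum_{\tau:\ \la(\zeta+\tau T)\in2\pi\bZ}\chi(\tau)\,\frac1T\int_0^Te^{i\la\tau t}F_{\tau,\la}(e^{tX}y)\,dt .$$
There are $O(\la T)$ terms, so $|R(y)|\ls\la T^C\rho^{1+\delta}$ by Lemma \ref{means}.

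For general $y$, apply the closing property to the segment $|t|\le2L$ and lift horizontally. We obtain a periodic $y'$, with $T\ls L$, whose $X$-orbit is within $O(Le^{-cL})$ of that of $y$ for $|t|\le L$. Hence $|R(y)-R(y')|\ls\la\rho/L$, and (a) applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key} for $\kappa=-1$]
Fix a chain $\cH$ with $\la\ge0$. Let $u(s)$ be the projection to $\cH$ of $(\cosh r_\sigma)^{-1}U_\sigma\circ\Phi_\sigma^{-1}$. By \eqref{conj} and \eqref{jacobi}, its coefficients satisfy
\begin{equation}\label{rec}
a_mu^{m+1}+s(\la-bm)u^m+a_{m-1}u^{m-1}=-if(s)^m+\epsilon_m ,
\end{equation}
where $\epsilon=(\epsilon_m)$ is negligible in $\ell^2$, and $\|u(s)\|\ls\rho$. Since $u^m(s)=(\cosh r_\sigma)^{-1}\lan U_\sigma,e_m\circ\Phi_\sigma\ran$, the first six derivatives of $u^m(s)$ are $O((\La+|m|)^C\rho)$.

We claim that, for $|s|\le c/\La$,
\begin{equation}\label{edge}
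u^m(s)\text{ is negligible for }m=2,\ 3,\ -m_*,\ -m_*-1 .
\end{equation}

If $I$ is bounded above, \eqref{am} shows that $I\subset(-\infty,0]$, and $u^2=u^3=0$. Otherwise $2\in I$, and \eqref{am} gives
$$cm\le a_m\le C\La m\quad(m\ge2),\qquad\tfrac25\le a_{m-1}^2/a_m^2\le1\quad(m\ge3).$$
For $m\ge3$ put
$$\alpha_m=\frac{s(\la-bm)}{\sqrt{a_ma_{m-1}}},\qquad\beta_m=\sqrt{\frac{a_{m-1}}{a_m}} .$$
Then $|\alpha_m|\le1$ if $c$ is small. For $v_m=\sqrt{a_m}\,(u^{m+1},u^m)^t$, equation \eqref{rec} reads
$$v_m=\mathsf T_mv_{m-1}+\binom{\epsilon_m/\sqrt{a_m}}0,\qquad\mathsf T_m=\begin{pmatrix}-\alpha_m&-\beta_m\\\beta_m^{-1}&0\end{pmatrix}.$$

We use a standard argument for Jacobi matrices with coefficients of bounded variation, cf. \cite{JN}. The matrix $\mathsf T_m$ preserves the form
$$\beta_m^{-1}|x|^2+\alpha_m\,{\rm Re}\,x\bar y+\beta_m|y|^2,$$
which is uniformly positive definite. The sequences $\alpha_m^4$ and $\beta_m^4$ are bounded rational functions of $m$ of degree at most $4$. So $\alpha_m$ and $\beta_m$ have uniformly bounded variation. Consequently all products of consecutive $\mathsf T_m$, and their inverses, are uniformly bounded. For every $n\ge3$,
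$$|v_2|\ls|v_n|+\|\epsilon\|\sqrt{\log n}.$$
Since $\sum|v_n|^2/a_n\ls\rho^2$ and $\sum_{3\le n\le e^L}1/a_n\ge cL/\La$, there is $n\le e^L$ with $|v_n|^2\ls\La\rho^2/L$. By (a), $v_2$ is negligible.

The lower end is similar. If $I$ has a least element $m_0$, then $m_0\ge-b\la$ by \eqref{am}, and there is nothing to prove. Otherwise $m_*$ has been chosen so that $m+b\la\le-4$ for $m\le1-m_*$. By \eqref{am}, the same estimates then hold as $m$ decreases from $-m_*$, with $2-m_*-m$ in the role of $m$. This proves \eqref{edge}.

Let $\tilde u(s)=\sum_{m=-m_*}^2u^m(s)e_m$. By \eqref{rec} and \eqref{edge}, $D_s\tilde u(s)-f_\cH(s)$ is negligible for $|s|\le c/\La$. By (b), so are its Taylor coefficients at $0$ up to order $5$. Thus the Taylor coefficients of $\tilde u$ form an approximate solution, and Proposition \ref{alg} applies.
\end{proof}

\section{The case where $\Sigma$ is a torus}\label{s:nil}

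Here $\cF=M\times S^1$. We call $s$ {\it admissible} if $s=(bj\ell/\pi-2)^{-1/2}$ for a large integer $j$.

\begin{lemma}\label{nilmin}
Let $s$ be admissible. All orbits of $D_s$ are closed, with period $T=2\pi/(bs)$. Their projections are the minimizers in the class of the $j$-th power of the fibre, and this class is stable.
\end{lemma}

\begin{proof}
We follow Hurwitz's proof of the isoperimetric inequality. On the universal cover $\bC\times\bR$, we have $\theta=dz+\frac b2{\rm Im}(\bar x\,dx)$. A loop in the class has $x(t)=\sum x_ne^{-inbst}$, and $\nu=\theta(\dot x,\dot z)$ satisfies
\begin{equation}\label{area}
\int_0^T\nu\,dt=j\ell-b\pi\sum n|x_n|^2 .
\end{equation}
Its energy is therefore
$$2sj\ell-s^2T+\int_0^T(\nu-s)^2dt+2\pi bs\sum(n^2-n)|x_n|^2 .$$
The last two terms vanish exactly when $\nu=s$ and $x=x_0+x_1e^{-ibst}$. In this case \eqref{area} gives $|x_1|=1/(bs)$, and these are the orbits of $D_s$.

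If the two terms add up to $d^2$, then $\nu-s$ in $L^2$, and $x-x_0-x_1e^{-ibst}$ in $H^1$, are $O(T^Cd)$. By \eqref{area}, so is $|x_1|-1/(bs)$. Stability follows.
\end{proof}

Let $P_s$ be the average along these closed orbits. It is the orthogonal projection onto $\ker D_s$. Set $\Psi_s=P_sf(s)$, and denote by $A$ and $B$ the means of $f_0$ and $f_2$. By Lemma \ref{var},
\begin{equation}\label{Psi}
\Psi_s\ge0,\qquad\min\Psi_s\ls s^{-C}\rho^2,\qquad\int_\cF\Psi_s=A+s^2B .
\end{equation}

\begin{lemma}\label{equi}
If $\ph$ has mean zero on each $M\times\{v\}$, then $\|P_s\ph\|_\infty\ls s^c\|\ph\|_{C^5}$.
\end{lemma}

\begin{proof}
Expanding in a Fourier series along $Z$, we may assume that $Z\ph=i\la\ph$ and $\|\ph\|_{C^3}\le1$. Let $\mathsf A_\tau$ denote the average along the flow of $X$ over the times $[0,\tau]$.

For $1\le\tau$ and $0\le t\le\tau$, the flows of $X$ and $D_s$ are $O(s\tau^3)$ apart. Along an orbit of $D_s$, the vector $v$ rotates uniformly. Hence
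$$\|P_s\ph\|_\infty\ls s\tau^3+\int_{S^1}\sup_M|\mathsf A_\tau\ph(\cdot,v)|\,dv .$$
It suffices to bound the last integral by $C\tau^{-c}$ and to take $\tau=s^{-1/4}$.

For a function $\psi$ on the torus $\Sigma$, Fourier expansion shows that $\mathsf A_\tau\psi$ differs from the mean of $\psi$ by $O(\omega(v)\|\psi\|_{C^3})$. Here
$$\omega(v)=\sum_{\xi\ne0}|\xi|^{-3}\min\big(1,(\tau|\xi\cdot v|)^{-1}\big),\qquad\int_{S^1}\omega\,dv\ls\tau^{-1/2},$$
and $\xi$ runs over the dual lattice. This settles the case $\la=0$.

For $\la\ne0$ we use van der Corput's method. Fix $v$. Since $[X,Y]=-bZ$, an integration by parts in $Y$ gives $\lan\ph\circ e^{tX},\ph\ran_{L^2(M)}=O((1+|t|)^{-1})$. So, for $U\ge1$, the function $\psi=|\mathsf A_U\ph|^2$ has mean $O(U^{-1/2})$. It is a function on $\Sigma$, with $\|\psi\|_{C^3}\ls U^3$. By the Cauchy--Schwarz inequality,
$$|\mathsf A_\tau\ph|\ls U/\tau+(\mathsf A_\tau\psi)^{1/2}\ls U/\tau+U^{-1/4}+U^{3/2}\omega(v)^{1/2}.$$
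Take $U=\tau^{1/10}$ and integrate in $v$.
\end{proof}

The chains with $\la\ge0$ are of three kinds.
\begin{enumerate}
\item[(i)] The {\it trivial} chains, each spanned by a function $e_m$ of $v$ alone.
\item[(ii)] The chains with $\la>0$. By \eqref{am}, $I=[m_0,\infty)$, with $|m_0|\ls\La^2$, and $a_m^2=\frac12b\la(m-m_0+1)$. We put $E=\bC e_{m_0}$.
\item[(iii)] The chains with $\la=0$ and $e_m=e^{i\xi\cdot x}e^{im\phi}$, $m\in\bZ$, where $\xi\ne0$ and $\phi$ is the angle from $\xi$ to $v$. Here $a_m=|\xi|/2$. We put $E=\bC e_0+\bC e_1$.
\end{enumerate}
Lemma \ref{equi} applies to the elements of the nontrivial chains.

\begin{lemma}\label{lower}
Let $\cH$ be nontrivial, $r\in E$ and $0<s_*\le c\La^{-C}$. There is an admissible $s\in[s_*/2,s_*]$ such that $\|P_sr\|\ge c(s/\La)^{1/2}\|r\|$.
\end{lemma}

\begin{proof}
In case (ii), identify $\cH$ with the space of a harmonic oscillator with vacuum $e_{m_0}$ and annihilation operator $\mathsf a$. By \eqref{jacobi},
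$$\frac{iD_s}{bs}=(\mathsf a^*-\alpha)(\mathsf a-\alpha)-p,\qquad\alpha^2=\frac\la{2bs^2},\qquad p=\alpha^2+\frac\la b-m_0 .$$
For admissible $s$, the number $p=\la j\ell/2\pi-m_0$ is a positive integer. Hence $\|P_se_{m_0}\|^2=e^{-\alpha^2}\alpha^{2p}/p!$. Since $|p-\alpha^2|\le\alpha$, Stirling's formula shows that this is at least $c/\alpha$.

In case (iii), $\ker D_s$ is spanned by $e^{i\xi\cdot x}e^{iR\sin\phi}$, where $R=|\xi|/(bs)$. For $r=\alpha e_0+\beta e_1$,
\begin{align*}
\|P_sr\|&=|\alpha J_0(R)+\beta J_1(R)|\\
&=\sqrt{\frac2{\pi R}}\,\Big|\alpha\cos\big(R-\tfrac\pi4\big)+\beta\sin\big(R-\tfrac\pi4\big)\Big|+O(R^{-3/2}\|r\|).
\end{align*}
As $s$ runs over the admissible values in $[s_*/2,s_*]$, $R$ crosses an interval longer than $2\pi$, in steps $O(\La s_*)$. One of these values is as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key} for $\kappa=0$]
The operator $P_s$ annihilates the trivial chains with $m\ne0$. So $\Psi_s=A+s^2B+O(s^c\rho)$ by Lemma \ref{equi}. By \eqref{Psi} and (a), $A$ is negligible.

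Let $\cH$ be nontrivial. Eliminating the extreme modes one at a time, we can write any finite combination of the $e_m$ as $Xu+r$, with $r\in E$. In case (ii) we eliminate from the top. Since $a_m$ is nondecreasing, $|a_mu^m|$ is bounded by the $\ell^1$ norm of the given coefficients. We thus define recursively $u_j\in\cH$, with modes in $[-m_*,2]$, and $r_j\in E$, such that
\begin{equation}\label{div}
Xu_j+Wu_{j-1}=(f_j)_\cH-r_j,\qquad0\le j\le5 .
\end{equation}
Their norms are $O(\La^{C_1}\|f_\cH\|)$, with $C_1$ an absolute constant.

Assume that $r_0,\dots,r_{j-1}$ are negligible. Applying $P_s$ to $f_\cH(s)-D_s\sum_{i\le j}s^iu_i$, we find
$$(\Psi_s)_\cH=s^jP_sr_j+O\big(\La^C(s^{j+1}\rho+\rho^{1+\delta})\big).$$
On the other hand, by \eqref{Psi} and Lemma \ref{equi},
$$|\lan\Psi_s,P_sr_j\ran|\le(A+s^2B)\|P_sr_j\|_\infty\ls\La^Cs^c(A+s^2B)\|r_j\| .$$
For $s$ as in Lemma \ref{lower}, these two estimates give
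\begin{equation}\label{rj}
\|r_j\|\ls\La^C\big(s^{c+1-j}|B|+s^{1/2}\rho+s^{-j-1}\rho^{1+\delta}\big).
\end{equation}
We take $s_*=\rho^\eta$. If this violates the condition $s_*\le c\La^{-C}$, then $r_j=O(\La^C\rho)$ is already negligible. Since $|B|\ls\rho$, \eqref{rj} shows that $r_0$, and then $r_1$, are negligible.

We can now estimate $B$. By \eqref{div},
$$f_\cH(s)=D_s(u_0+su_1)+r_0+sr_1+s^2\big((f_2)_\cH-Wu_1\big).$$
Sum over all nontrivial chains, including the conjugate ones with $\la<0$. By \eqref{size}, if $N_0$ is large enough, each series converges in $C^5$ to a function of norm $O(\rho)$. Separating the chains with $\La\le\rho^{-\eta}$ from the others, we see that the sums of the $r_0$ and of the $r_1$ are negligible in the uniform norm. Lemma \ref{equi}, applied to the coefficient of $s^2$, gives
$$\Psi_s=A+s^2B+O(\rho^{1+\delta}+s^{2+c}\rho).$$
By \eqref{Psi} and (a), $B$ is negligible.

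Returning to \eqref{rj}, we find inductively that $r_2,\dots,r_5$ are negligible. So the $u_j$ form an approximate solution, and Proposition \ref{alg} applies to every nontrivial chain.

It remains to consider the trivial chains. For $m=0$, $f_\cH$ is given by $A$ and $B$. For $m=\pm1$, $W$ is invertible on $\cH$, so $f_\cH$ has the form \eqref{pot} and vanishes by \eqref{orth}.

For $m=\pm2$, let $v$ be the direction of a family of closed geodesics of $\Sigma$. The holonomy of $\theta$ varies linearly, at a nonzero rate, across this family. So the horizontal lifts close up for a dense set of its members. Such a lift is a minimizer, because its projection is a minimizer of the same length. By Lemma \ref{var}, $\int_Mf_0(\cdot,v)\ge0$ for these $v$, hence for all $v$. This function of $v$ has mean $A$, so its coefficients of modes $\pm2$ are bounded by $A$.
\end{proof}

\section{The case where the geometry is $S^3$, $S^2\times\bR$ or $\Sol$}\label{s:flex}

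Suppose that $k\ne0$ is a nonnegative symmetric 2-tensor, and that every class contains a minimizer $\gamma$ with $k(\dot\gamma,\dot\gamma)\equiv0$. Then the metrics $g_0+tk$, $t>0$, have the same marked length spectrum as $g_0$. They have larger volume, so $g_0$ is not locally rigid. We construct such a $k$ in each case. Let $\Gamma$ be the group of deck transformations.

For $S^3$ there are finitely many classes. It suffices to take $k$ supported away from one minimizer in each.

For $S^2\times\bR$, let $K$ be the closure of the image of $\Gamma$ in $O(3)$. A minimizer for an element with image $Q\in K$ lies over any chosen arc in $S^2$ realizing the least displacement of $Q$. If $K$ is finite, choose one arc for each $Q$, and let $S$ be the union of their $K$-translates. Otherwise, since $\Gamma$ is virtually cyclic, $K$ preserves an axis. The least displacement is then realized at a pole or along the equator, and we let $S$ be the union of the poles and the equator. In both cases we take $k$ supported away from the image of $S\times\bR$.

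For $\Sol$ we have, up to scaling, $g_0=dz^2+e^{2z}dx^2+e^{-2z}dy^2$, and the tensor $dz^2$ descends to $M$. The next proposition allows us to take $k=\ph\,(g_0-dz^2)$, with $\ph\ge0$ supported in $B$. It therefore completes the proof of Theorem \ref{main}.

\begin{proposition}
If $M$ has $\Sol$ geometry, there is a ball $B\subset M$ such that every nontrivial class contains a minimizer which is tangent to $\de_z$ or disjoint from $B$.
\end{proposition}

\begin{proof}
The horizontal translations in $\Gamma$ form a lattice $\cL\subset\bR^2$, with no nonzero vector on the axes. There is $\gamma_0\in\Gamma$ which raises $z$ by some $\tau>0$ and has linear part ${\rm diag}(e^{-\tau},e^\tau)$. The group generated by $\cL$ and $\gamma_0$ has finite index $n$ in $\Gamma$, cf. \cite[\S4]{S}.

Let $\gamma\in\Gamma\setminus\{1\}$. If $\gamma$ translates $z$ by $t\ne0$, its action on $(x,y)$ has a fixed point. The vertical line through this point gives a minimizer, of length $|t|$.

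If $\gamma$ preserves $z$, its linear part is ${\rm diag}(\pm1,\pm1)$. Since $\gamma$ has no fixed points and $\gamma^2$ is not a nonzero translation along an axis, $\gamma\in\cL$. If $\gamma$ reflects $z$, we may assume, after conjugation, that it preserves a level in $[0,\tau]$. It acts there as a glide reflection exchanging the directions of the axes.

In both of these last cases, $\gamma$ commutes with the translations by $te$, $t\in\bR$, for a horizontal vector $e$ with $|e_1|,|e_2|\asymp1$. Lift a minimizer to a shortest path $\beta$ from a point $P$ to $\gamma P$, with unit speed and length $T$. All translates $\beta+te$ give minimizers in the same class.

Along $\beta$ put $v_1=e^z\dot x$ and $v_2=e^{-z}\dot y$. Then $e^zv_1$ and $e^{-z}v_2$ are constant, and
$$\dot z^2=1-v_1^2-v_2^2,\qquad\ddot z=v_1^2-v_2^2 .$$
If $|v_1v_2|>\frac14$, then $z$ varies by at most $\log4$. The endpoints of $\beta$ can then be joined by a path of length $O(1+\log(1+T))$, so $T\ls1$. This concerns finitely many classes. We choose the centre of $B$ away from one minimizer in each of them.

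Assume now that $|v_1v_2|\le\frac14$. The path $\beta$ cannot cross a level $z={\rm const}$ transversally four times. Otherwise it would contain three consecutive arcs lying alternately above and below that level. Permuting the last two by horizontal translations, we would get a shortest path with a corner.

Since $z$ is periodic or has at most one critical point, it has at most five intervals of monotonicity on $\beta$. Moreover $|\ddot z|>\frac12$ wherever $|\dot z|\le\frac12$. So $\beta$ meets any horizontal slab of thickness $2\varepsilon$ in at most five arcs, each of length $O(\sqrt\varepsilon)$.

Let $B$ have radius $\varepsilon$. For each $i\in\bZ$, the centres of its lifts at heights in $[i\tau,(i+1)\tau)$ form at most $n$ cosets of $\cL$. In the Euclidean metric of the level $z=i\tau$, the lattice $\cL$ is discrete uniformly in $i$, and $e$ has length comparable to $e^{|i|\tau}$. Call $t$ {\it $i$-bad} if $\beta+te$ meets one of these lifts. There is $c>0$ such that, for small $\varepsilon$, the $i$-bad points of any interval of length at most $ce^{-|i|\tau}$ are covered by $5n$ intervals of length $C\sqrt\varepsilon\,e^{-|i|\tau}$.

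We conclude with a nested interval construction, as in \cite{D}. Fix an integer $J$ such that $q=e^{J\tau}$ satisfies $\lfloor q\rfloor>30nJ$, and take $\varepsilon$ with $C\sqrt\varepsilon\le cq^{-2}$. Suppose that a closed interval $I_j$ of length $cq^{-j}$ contains no $i$-bad point with $|i|<(j-1)J$. For $j=1$ this is no restriction.

The $i$-bad points of $I_j$ with $(j-1)J\le|i|<jJ$ are covered by $10nJ$ intervals of length $cq^{-j-1}$. Each of them meets at most three among $\lfloor q\rfloor$ consecutive subintervals of $I_j$ of that length. So one of these subintervals can serve as $I_{j+1}$.

For $t\in\bigcap_jI_j$, the path $\beta+te$ projects to a minimizer disjoint from $B$. The radius $\varepsilon$ does not depend on the class.
\end{proof}

\begin{thebibliography}{MNS}

\bibitem[A]{A} Assenza, V., de Simoi, J., Marshall Reber, J., Terek, I., \textit{Marked length spectrum rigidity for Anosov magnetic surfaces}, arXiv:2409.20545.

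\bibitem[BMR]{BMR} Beaufort, L.-B., Mu\~noz-Thon, S., Richardson, S., \textit{Marked magnetic action rigidity}, arXiv:2604.08262.

\bibitem[BVY]{BVY} Bolsinov, A. V., Veselov, A. P., Ye, Y., \textit{Chaos and integrability in $SL(2,\bR)$-geometry}, Russian Math. Surveys 76 (2021), 557--586.

\bibitem[BK]{BK} Burns, K., Katok, A., \textit{Manifolds with non-positive curvature}, Ergodic Theory Dynam. Systems 5 (1985), 307--317.

\bibitem[C]{C} Croke, C. B., \textit{Rigidity for surfaces of non-positive curvature}, Comment. Math. Helv. 65 (1990), 150--169.

\bibitem[CDS]{CDS} Croke, C. B., Dairbekov, N. S., Sharafutdinov, V. A., \textit{Local boundary rigidity of a compact Riemannian manifold with curvature bounded above}, Trans. Amer. Math. Soc. 352 (2000), 3937--3956.

\bibitem[CK]{CK} Croke, C. B., Kleiner, B., \textit{Conjugacy and rigidity for manifolds with a parallel vector field}, J. Differential Geom. 39 (1994), 659--680.

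\bibitem[D]{D} Dani, S. G., \textit{On orbits of endomorphisms of tori and the Schmidt game}, Ergodic Theory Dynam. Systems 8 (1988), 523--529.

\bibitem[E]{E} Eberlein, P., \textit{Geometry of 2-step nilpotent groups with a left invariant metric}, Ann. Sci. \'Ecole Norm. Sup. 27 (1994), 611--660.

\bibitem[Eb]{Eb} Ebin, D. G., \textit{The manifold of Riemannian metrics}, Proc. Sympos. Pure Math. 15 (1970), 11--40.

\bibitem[GoL]{GoL} Gou\"ezel, S., Lefeuvre, T., \textit{Classical and microlocal analysis of the X-ray transform on Anosov manifolds}, Anal. PDE 14 (2021), 301--322.

\bibitem[GL]{GL} Guillarmou, C., Lefeuvre, T., \textit{The marked length spectrum of Anosov manifolds}, Ann. of Math. 190 (2019), 321--344.

\bibitem[GK]{GK} Guillemin, V., Kazhdan, D., \textit{Some inverse spectral results for negatively curved 2-manifolds}, Topology 19 (1980), 301--312.

\bibitem[JN]{JN} Janas, J., Naboko, S., \textit{Jacobi matrices with absolutely continuous spectrum}, Proc. Amer. Math. Soc. 127 (1999), 791--800.

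\bibitem[KH]{KH} Katok, A., Hasselblatt, B., \textit{Introduction to the Modern Theory of Dynamical Systems}, Cambridge Univ. Press, 1995.

\bibitem[MNS]{MNS} Marques, F. C., Neves, A., Sun, A., \textit{Rigidity and non-rigidity of the stable norm on $T^n$}, arXiv:2608.15376.

\bibitem[O]{O} Otal, J.-P., \textit{Le spectre marqu\'e des longueurs des surfaces \`a courbure n\'egative}, Ann. of Math. 131 (1990), 151--162.

\bibitem[S]{S} Scott, P., \textit{The geometries of 3-manifolds}, Bull. London Math. Soc. 15 (1983), 401--487.

\end{thebibliography}
\end{document}
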